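\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper, hmargin=3.2cm, vmargin=2.8cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\title[The reverse isoperimetric inequality]{Needle decomposition for stationary spacetimes and the reverse isoperimetric inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setlist[enumerate]{label={(\roman*)}}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
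\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove the reverse isoperimetric inequality of Cveti\v{c}, Gibbons, Kubiz\v{n}\'ak and Pope for stationary asymptotically anti-de Sitter black holes in all dimensions $D\ge4$, together with the three inequalities conjectured by Dolan, Kastor, Kubiz\v{n}\'ak, Mann and Traschen in the de Sitter case. The only curvature assumption is the null energy condition, and the only symmetry assumption is one Killing field. The proof is a needle decomposition for the Fermat Lagrangian, which takes the value $\infty$ in ergoregions and beyond cosmological horizons.
\end{abstract}

\maketitle

\section{Introduction}

If the cosmological constant $\Lambda$ is allowed to vary, the first law of black hole mechanics acquires a term $V\de P$, where $P=-\Lambda/8\pi$. The coefficient $V$ is the \emph{thermodynamic volume} of the black hole~\cite{KRT,CGKP}; see~\cite{KMT} for a survey. Write the dimension of spacetime as $D=n+1=m+2$, let $\omega$ be the area of the unit sphere $S^m$, and let
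\[
  V_0(A):=\frac{\omega}{n}\Big(\frac{A}{\omega}\Big)^{n/m}
\]
be the volume of a ball in $\RR^n$ with boundary area $A$. A Schwarzschild--anti-de Sitter black hole with horizon area $A$ has $V=V_0(A)$. Cveti\v{c}, Gibbons, Kubiz\v{n}\'ak and Pope~\cite{CGKP} conjectured that every stationary asymptotically anti-de Sitter black hole satisfies the \emph{reverse isoperimetric inequality} $V\ge V_0(A)$. For $\Lambda>0$, Dolan, Kastor, Kubiz\v{n}\'ak, Mann and Traschen~\cite{DKKMT} conjectured the same inequality for the black hole horizon and for the cosmological horizon, and an isoperimetric inequality in the usual direction for the region between them.

\medskip
The main evidence for these conjectures comes from explicit families of solutions~\cite{CGKP,DKKMT} and from thin black rings~\cite{AKMS}. Feng and L\"u~\cite{FengLu} derived the anti-de Sitter inequality from the null energy condition for static metrics depending on one radial variable. A proof in Einstein gravity is proposed in~\cite{Kumar}; as we understand it, that argument compares a round horizon with its deformations, rather than treating an arbitrary stationary solution. The super-entropic black holes of~\cite{HKM} violate the inequality, but they have noncompact horizons and a different conformal infinity.

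\medskip
In this work we prove the conjectures for spacetimes with the standard asymptotics. The horizon may be rotating, degenerate or disconnected, and may have any topology. We assume neither axisymmetry nor the existence of a timelike Killing field, so black holes with a single helical Killing field~\cite{DSW} are allowed.

\medskip
We remark that our fall-off condition excludes slowly decaying scalar fields, such as those of the gauged supergravity examples in~\cite{CGKP}, for which the thermodynamic volume also involves the scalar potential. We do not address the refinement involving angular momentum proposed in~\cite{AFH}.

\subsection{The reverse isoperimetric inequality}

A \emph{stationary exterior} is a spacetime $(M,g)$ with a Killing field $\xi$ which extends from an asymptotically (anti-)de Sitter end to a non-expanding horizon and satisfies the null energy condition; see Assumptions~\ref{as:stat}--\ref{as:nec} in Section~\ref{sec:assumptions}. The flux of $\xi$ defines a measure $\mm$ on the space of its orbits. If $\Sigma_\delta$ is a large coordinate sphere and $B_\delta$ is the region between $\Sigma_\delta$ and the horizon, we set
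\begin{equation}\label{eq:Vdef}
  V:=\lim_{\delta\to0}\big[V_0(|\Sigma_\delta|)-\mm(B_\delta)\big].
\end{equation}
This is a renormalized volume of the type introduced in~\cite{KRT}. In Section~\ref{sec:smarr} we show that it is the volume which appears in the Smarr relation, that is, the thermodynamic volume.

\begin{theorem}[Reverse isoperimetric inequality]\label{thm:rii}
Let $(M,g)$ be a stationary exterior of dimension $D\ge4$ whose horizon has total area $A$. Then the limit~\eqref{eq:Vdef} exists in $[0,\infty]$, and
\[
  V\ge V_0(A).
\]
If $A>0$ and $g$ solves the vacuum Einstein equations, then equality holds if and only if $g$ is a Schwarzschild--(anti-)de Sitter metric.
\end{theorem}

Theorem~\ref{thm:rii} is proved in Section~\ref{sec:rii}. In vacuum it is equivalent to a sharp inequality between mass, angular momenta, surface gravity and area, see Corollary~\ref{cor:mass}.

\subsection{The volume between two horizons}

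Suppose now that $\Lambda>0$ and that $M$ contains a cosmological horizon of area $A_c$, in the sense of Assumption~\ref{as:cosmo}. Denote by $A_h\ge0$ the total area of the black hole horizons, and by $O$ the region between the horizons. Let $V_h$ be the volume~\eqref{eq:Vdef} of $M$, and let $V_c$ be the volume~\eqref{eq:Vdef} of the part of $M$ beyond the cosmological horizon, so that $V_c=V_h+\mm(O)$.

\begin{theorem}\label{thm:ds}
In this situation,
\[
  V_h\ge V_0(A_h),\qquad V_c\ge V_0(A_c),\qquad
  \mm(O)\le V_0(A_c)-V_0(A_h).
\]
In particular $\mm(O)\le V_0(A_c+A_h)$.
\end{theorem}

The first two inequalities and the last one are those conjectured in~\cite{DKKMT}. The three displayed inequalities are equalities for all Schwarzschild--de Sitter black holes.

\subsection{Needle decomposition}

Needle decomposition reduces an inequality on a weighted manifold to inequalities on a family of minimizing curves~\cite{Klartag}. Assouline and Manini~\cite{AM}, building on~\cite{Assouline}, extended it to Lagrangians which may be infinite outside a cone. Their idea is that such a Lagrangian behaves like a Tonelli Lagrangian near any velocity in the interior of its domain. As long as the transport rays have such velocities, the measure therefore disintegrates along them, with smooth densities that satisfy a Riccati inequality.

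\medskip
We apply this idea to the Fermat Lagrangian of a stationary spacetime, whose action is the travel time of light. It is infinite outside a cone wherever $\xi$ is spacelike~\cite{CJS}. We do not quote the theorem of~\cite{AM}, because its compactness assumption on minimizers between pairs of points may be violated by light rays of zero Killing energy, whose velocities lie on the boundary of the cone. Our rays issue from a surface instead. Conservation of the Killing energy keeps their velocities in the interior of the cone, and the decomposition can be constructed directly (Theorem~\ref{thm:needle}). The null energy condition becomes the statement that the $m$-th root of each needle density is concave.

\medskip
In the static case, the estimate along a needle goes back to Brendle's version~\cite{Brendle} of the Heintze--Karcher inequality~\cite{HK}. It was formulated with null hypersurfaces in~\cite{WWZ}, and Willmore-type and isoperimetric inequalities for substatic manifolds were obtained in~\cite{BF}. For the relation between the null energy condition and transport along null hypersurfaces see~\cite{CMM}.

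\subsection{Structure of the paper}
In Section~\ref{sec:setting} we state our assumptions and study the transport rays. In Section~\ref{sec:needle} we construct the needle decomposition. Theorems~\ref{thm:rii} and~\ref{thm:ds} are proved in Sections~\ref{sec:rii} and~\ref{sec:ds}. In Section~\ref{sec:smarr} we identify $V$ with the thermodynamic volume.

\section{Stationary exteriors and the Fermat Lagrangian}\label{sec:setting}

\subsection{Assumptions}\label{sec:assumptions}

We use the signature $(-+\dots+)$. Let $n\ge3$, $m=n-1$ and $\epsilon\in\{-1,1\}$. We normalize $\Lambda=\epsilon nm/2$, so that the vacuum equations read $\Ric=\epsilon ng$. The round metric on $S^m$ is denoted by $\sigma$.

\medskip
Let $B$ be a compact connected $n$-manifold whose boundary is the disjoint union of a sphere $S_\infty$ and a closed manifold $H$, possibly empty or disconnected. Let $z:B\to[0,\infty)$ be smooth and vanish exactly on $S_\infty$. Set
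\[
  \bar M:=\RR\times B,\qquad \sI:=\RR\times S_\infty,\qquad \cH:=\RR\times H,\qquad M:=\bar M\setminus\sI .
\]
Denote by $t:\bar M\to\RR$ and $\pi:\bar M\to B$ the projections, and let $\xi:=\partial_t$. A \emph{stationary exterior} is a Lorentzian metric $g$ on $M$ with the following properties.

\begin{enumerate}[series=assumptions,label={(\Roman*)}]
\item\label{as:stat} The metric $\bar g:=z^2g$ extends to a smooth Lorentzian metric on $\bar M$, for which $\xi$ is a Killing field and $\de t$ is timelike. The future is the direction of increasing $t$.
\item\label{as:asympt} Near $\sI$ there are coordinates $(\tau,z,x)\in\RR\times[0,z_0)\times S^m$ in which
\begin{equation}\label{eq:FG}
  \bar g=-\epsilon\,\de z^2+\epsilon\Big(1-\frac{\epsilon z^2}{4}\Big)^2\de\tau^2+\Big(1+\frac{\epsilon z^2}{4}\Big)^2\sigma+z^n\Theta+O(z^{n+1}).
\end{equation}
Here $\Theta$ is a symmetric tensor on $\sI$, and the error is $z^{n+1}$ times a smooth family of such tensors. In these coordinates $t=\tau+cz$ for a constant $c$, and $\xi=\partial_\tau+Y$ for a Killing field $Y$ of $\sigma$. If $\epsilon=1$, then $\partial_z$ is future-directed.
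\item\label{as:horizon} The hypersurface $\cH$ is null and has zero expansion, and future-directed timelike vectors along $\cH$ point out of $M$.
\item\label{as:visible} Every point of $M$ is the endpoint of a future-directed causal curve starting on $\sI$.
\item\label{as:nec} $\Ric(v,v)\ge0$ for every null vector $v\in TM$.
\end{enumerate}

\begin{remark}
Formula~\eqref{eq:FG} is the Fefferman--Graham expansion. It holds, with $\Theta$ trace-free, for smoothly conformally compact vacuum metrics with conformal infinity $\epsilon\,\de\tau^2+\sigma$~\cite{FG}. The slices of $t$ cross the future horizon, as in ingoing Eddington--Finkelstein coordinates. For $\epsilon=1$ the boundary $\sI$ is past infinity; future infinity is treated by reversing time. Every Killing horizon has zero expansion, but we do not require $\xi$ to be null on $\cH$.
\end{remark}

For Theorem~\ref{thm:ds} we take $\epsilon=1$ and assume in addition:
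\begin{enumerate}[resume*=assumptions]
\item\label{as:cosmo} A closed connected hypersurface $S_c$ in the interior of $B$ divides $B$ into two compact domains, one with boundary $S_\infty\cup S_c$ and one, denoted by $O$, with boundary $S_c\cup H$. The field $\xi$ is null and normal to $\cH_c:=\RR\times S_c$. Future-directed timelike vectors along $\cH_c$ point into $\RR\times O$, and every point of $\sI$ lies in the causal past of $\cH_c$.
\end{enumerate}

The form $\iota_\xi\vol_g$ is the pullback of a form on $B\setminus S_\infty$, and $\mm$ is the corresponding measure. Equivalently, $\mm$ is the Riemannian volume of the slice $\{t=0\}$ weighted by the lapse. For small $\delta>0$ let
\[
  B_\delta:=\{z\ge\delta\}\subseteq B,\qquad \Sigma_\delta:=\{t=0,\ z=\delta\},\qquad r(\delta):=\frac1\delta+\frac{\epsilon\delta}{4}.
\]
By~\eqref{eq:FG}, the area element of $\Sigma_\delta$ is $r(\delta)^m\big(1+\frac12\delta^n\tr_\sigma\Theta+O(\delta^{n+1})\big)\de\sigma$. Hence
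\begin{equation}\label{eq:V0expansion}
  nV_0(|\Sigma_\delta|)=\omega\, r(\delta)^n+\frac{n}{2m}\int_{S^m}\tr_\sigma\Theta\,\de\sigma+O(\delta),
\end{equation}
where integrals of $\Theta$ are always taken over $\{\tau=0\}\subseteq\sI$.

\medskip
It is convenient to attach thin collars to $\partial B$ and to extend $\bar g$ to them so that~\ref{as:stat} still holds. Causal curves are taken in this extension. No curvature condition is imposed on the collars.

\begin{lemma}\label{lem:noreturn}
A future-directed causal curve which meets $\cH$ or $\cH_c$ never returns to the side of that hypersurface containing $\sI$. If it enters the opposite side, it stays there.
\end{lemma}
\begin{proof}
Let $d$ be a $\xi$-invariant defining function of the hypersurface, positive on the side of $\sI$. The maximum of $\de d(v)$ over causal vectors $v$ with $\de t(v)=1$ is a Lipschitz function of the base point, and it vanishes where $d=0$. Thus $\dot d\le K|d|$ along causal curves parametrized by $t$, for some constant $K$, and the claim follows from Gronwall's inequality.
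\end{proof}

In particular, under~\ref{as:cosmo} the part of $M$ between $\sI$ and $\cH_c$ is itself a stationary exterior, with horizon $\cH_c$.

\subsection{Potentials and transport rays}

The \emph{Fermat Lagrangian} is defined on nonzero vectors $v\in TB$ by
\[
  L(v):=\inf\{s>0\,:\,s\xi+v\text{ is causal}\}\in(0,\infty].
\]
The action of a curve in $B$ is the least time in which a signal can traverse it. Where $\xi$ is timelike, $L$ is a Randers metric. Where $\xi$ is spacelike, $L$ is infinite outside a cone, and the interior of this cone consists of the projections of future-directed null vectors $k$ with $g(k,\xi)<0$.

\begin{definition}
A \emph{source} is a pair $(C,U)$ of one of the following two types.
\begin{enumerate}[label=(\alph*)]
\item $C=\{\tau=0\}\subseteq\sI$ and $U=B$. We write $\de p$ for the measure $\de\sigma$ on $C$.
\item Under~\ref{as:cosmo}, $C\subseteq\cH_c$ is the graph of a smooth function on $S_c$, and $U=O$. We write $\de p$ for the area measure of $C$.
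\end{enumerate}
The \emph{potential} of the source is
\[
  u(x):=\inf\{t(q)\,:\,q\in J^+(C),\ \pi(q)=x\},\qquad x\in U.
\]
A causal curve starting on $C$ is \emph{calibrated} if $t=u\circ\pi$ along it.
\end{definition}

Translating causal curves by the flow of $\xi$ shows that $u$ is $L$-dominated: its increase along a curve is at most the action of that curve. For the same reason, a causal curve from $C$ whose endpoint lies on the graph of $u$ is calibrated.

\medskip
For $p\in C$ let $\bar k_p$ be the future-directed null normal of $C$ which is transverse to $\RR\times\pi(C)$, points into $\RR\times U$, and satisfies $\bar g(\bar k_p,\xi)=-1$. In case~(a), $\bar k_p=\partial_z-\epsilon\partial_\tau$. Let $\gamma_p$ be the $\bar g$-geodesic with this initial velocity, and denote its velocity by $\bar k$. Since $\xi$ is Killing,
\begin{equation}\label{eq:energy}
  \bar g(\bar k,\xi)\equiv-1 .
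\end{equation}
In particular $\xi$ is transverse to the null hypersurface swept out by the $\gamma_p$ near $C$. Hence the short initial segments of the curves $\pi\circ\gamma_p$ foliate a collar of $\pi(C)$ in $U$.

\begin{lemma}\label{lem:potential}
The potential $u$ is bounded on $U$ and continuous on $U\setminus\pi(C)$. For every $x\in U\setminus\pi(C)$, the point $(u(x),x)$ lies in $J^+(C)$. Every causal curve from $C$ to this point is a segment of some $\gamma_p$, has no focal points of $C$ before its endpoint, and meets $\RR\times\pi(C)$ only at $p$.
\end{lemma}
\begin{proof}
By~\ref{as:visible} there is a causal curve from $\sI$ to a point over $x$. It meets $\RR\times\pi(C)$, so after a translation it passes through $C$. Thus $u(x)<\infty$.

In case~(a), suppose that a causal curve from $C$ to a point over $x$ meets $\sI$ for the last time at $t_1>0$. Then its remaining part can be translated by $-t_1$ so as to start on $C$, and it arrives earlier. By this observation and Lemma~\ref{lem:noreturn}, in both cases it suffices to consider curves in $\RR\times U$. When parametrized by $t$, these curves are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem the infimum defining $u(x)$ is attained, and $u$ is lower semicontinuous.

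\medskip
Let $\gamma$ be a causal curve from $C$ to $q=(u(x),x)$. The point $q$ is not in the open set $I^+(C)$, since otherwise an earlier point over $x$ would be. By~\cite[Th.~10.51]{ONeill}, $\gamma$ is a null geodesic normal to $C$, without focal points before $q$.

Take a point $q'$ on $\gamma$ slightly before $q$. Near $q$, the future light cone of $q'$ is a smooth hypersurface with normal $\dot\gamma$, and vectors $X$ with $\bar g(\dot\gamma,X)<0$ point into $I^+(q')$. The vector $-\xi$ cannot do so, hence $\bar g(\dot\gamma,\xi)\le0$.

We can now exclude the second null normal of $C$. In case~(a) with $\epsilon=1$ it has positive inner product with $\xi$. In case~(a) with $\epsilon=-1$ it leaves $\bar M$, so the curve would meet $\sI$ at a positive time. In case~(b) it is $\xi$, whose geodesic stays in $\cH_c$. Thus $\gamma$ is a segment of some $\gamma_p$. It does not return to $\RR\times\pi(C)$, by the second paragraph of the proof in case~(a) and by Lemma~\ref{lem:noreturn} in case~(b).

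\medskip
By~\eqref{eq:energy}, the light cone of $q'$ is, near $q$, the graph of a smooth function over a neighborhood of $x$. This function touches $u$ from above at $x$, so $u$ is upper semicontinuous at $x$. Finally, $u$ is bounded on the collar described above, and hence on $U$.
\end{proof}

We shall also need the time-reversed statement.

\begin{lemma}\label{lem:past}
Let $(C,O)$ be a source of type~{\rm(b)}. Then the function
\[
  u^-(y):=\sup\{t(q)\,:\,q\in J^-(C),\ \pi(q)=y\},\qquad y\in S_\infty,
\]
is finite and continuous. For every $y\in S_\infty$ there is $p\in C$ such that the past extension of $\gamma_p$ meets $\sI$ at $(u^-(y),y)$, with no focal points of $C$ in between.
\end{lemma}
\begin{proof}
Finiteness follows from the last condition in~\ref{as:cosmo}. Causal curves from $\sI$ to $C$ stay between $\sI$ and $\cH_c$, because $\sI$ is spacelike and by Lemma~\ref{lem:noreturn}. The proof of Lemma~\ref{lem:potential} now applies with time reversed.
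\end{proof}

\section{Needle decomposition}\label{sec:needle}

Fix a source $(C,U)$. From now on we parametrize $\gamma_p$ by a $g$-affine parameter $\lambda$ with $\dot\gamma_p=z^2\bar k$, so that $g(\dot\gamma_p,\xi)=-1$. The initial point corresponds to $\lambda_0=-\infty$ in case~(a), and to $\lambda_0=0$ in case~(b). In case~(a) we put $\lambda=0$ on a fixed small level set of $z$.

\medskip
Let $\ell(p)$ be the largest parameter up to which $\gamma_p$ stays in $\RR\times U$ and is calibrated. It is finite, because $u$ is bounded and calibrated curves do not return to $\sI$. It is upper semicontinuous in $p$, because $u$ is continuous. The restriction of $\gamma_p$ to $(\lambda_0,\ell(p)]$ is called a \emph{transport ray}, and the projection to $B$ of its interior is called a \emph{needle}.

\medskip
Let $J_1,\dots,J_m$ be the variation fields of the family $(\gamma_p)$ corresponding to a basis of $T_pC$ of unit $\de p$-volume. They are orthogonal to $\dot\gamma_p$. Set
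\[
  a_p(\lambda):=\det\big(g(J_i,J_j)\big)^{1/2m}.
\]
This function does not change if multiples of $\dot\gamma_p$ are added to the $J_i$. It is continuous, and by Lemma~\ref{lem:potential} it is smooth and positive on $(\lambda_0,\ell(p))$.

\begin{theorem}\label{thm:needle}
The following hold.
\begin{enumerate}
\item\label{it:disint} The needles are pairwise disjoint, and for every Borel function $f\ge0$ on $U$,
\[
  \int_U f\,\de\mm=\int_C\int_{\lambda_0}^{\ell(p)}f\big(\pi(\gamma_p(\lambda))\big)\,a_p(\lambda)^m\,\de\lambda\,\de p .
\]
\item\label{it:concave} Each $a_p$ is concave on $(\lambda_0,\ell(p))$. More precisely, if $\varsigma$ denotes the shear of the family $(\gamma_p)$, then
\[
  a_p''=-\frac{a_p}{m}\Big(\Ric(\dot\gamma_p,\dot\gamma_p)+|\varsigma|^2\Big).
\]
\item\label{it:horizon} The set $G\subseteq C$ of points whose transport ray ends on $\cH$ is closed. These rays meet $\cH$ transversally, and the area $A$ of $\{0\}\times H$ satisfies
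\[
  A\le\int_G a_p(\ell(p))^m\,\de p .
\]
\item\label{it:infinity} In case~{\rm(a)}, $a_p'(\lambda)\to-1$ as $\lambda\to-\infty$. For small $\delta$, each needle enters $B_\delta$ at a parameter $\lambda_\delta(p)<\ell(p)$ and does not leave it again, and
\[
  \int_C a_p(\lambda_\delta(p))^n\,\de p=nV_0(|\Sigma_\delta|)+O(\delta).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Phi(p,\lambda):=\pi(\gamma_p(\lambda))$. By Lemma~\ref{lem:potential}, $\Phi$ maps $\{\lambda_0<\lambda\le\ell(p)\}$ onto $U\setminus\pi(C)$.

Suppose that $\Phi(p,\lambda)=\Phi(p',\lambda')$ with $\lambda<\ell(p)$ and $\lambda'\le\ell(p')$. Since both rays are calibrated, $\gamma_p(\lambda)=\gamma_{p'}(\lambda')$. Following $\gamma_{p'}$ to this point and then $\gamma_p$ gives a calibrated curve, which is an unbroken geodesic by Lemma~\ref{lem:potential}. Hence $(p,\lambda)=(p',\lambda')$, and $\Phi$ is injective on $\{\lambda<\ell(p)\}$.

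The graph of $\ell$ is a null set, and so is its image under the smooth map $\Phi$. Since $\dot\gamma_p$ is null and orthogonal to the $J_i$, the Jacobian of $\Phi$ with respect to $\mm$ is
\[
  |\vol_g(\xi,\dot\gamma_p,J_1,\dots,J_m)|=|g(\xi,\dot\gamma_p)|\,a_p^m=a_p^m .
\]
This proves~\ref{it:disint}. Assertion~\ref{it:concave} is the Raychaudhuri equation combined with~\ref{as:nec}.

\medskip
We turn to~\ref{it:horizon}. The set $G$ is closed because $u$ is bounded and continuous. A null geodesic tangent to $\cH$ is a generator of $\cH$. The generators are defined for all $t\in\RR$, since $H$ is compact, so they do not meet $C$. Thus a transport ray can meet $\cH$ only transversally, and then it ends there.

Near each $p\in G$, the point $q(p)$ at which $\gamma_p$ meets $\cH$ is therefore a smooth function of $p$. Its derivatives differ from the $J_i$ by multiples of $\dot\gamma_p$, so the Jacobian of $q$ at $p\in G$ is $a_p(\ell(p))^m$. Let $\varpi:\cH\to\{0\}\times H$ be the projection along the generators. It preserves $m$-dimensional area, because $\cH$ has zero expansion.

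On every generator, the continuous function $t-u\circ\pi$ changes sign. By Lemma~\ref{lem:potential}, a point where it vanishes is the endpoint of a transport ray. Hence $\varpi\circ q$ maps $G$ onto $\{0\}\times H$, and~\ref{it:horizon} follows from the area formula.

\medskip
It remains to prove~\ref{it:infinity}. Near $S_\infty$ we have $u=O(z)$. The calibrated segment ending over a point with small $z$ is therefore short, and it coincides with the unique short segment of the family $(\gamma_p)$ ending over that point. Thus the initial parts of the needles fill a collar of $S_\infty$. Since needles are disjoint, they do not return to this collar.

Let $\bar g_0$ be the metric~\eqref{eq:FG} without its last two terms. The $\bar g_0$-geodesic with initial velocity $\bar k_p$ has $x\equiv p$ and $\tau=\tau_0(z)$, with $\tau_0$ independent of $p$. The Christoffel symbols of $\bar g$ and $\bar g_0$ differ by $O(z^{n-1})$. Hence $\gamma_p$ crosses the level $z$ at the point
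\[
  \big(\tau_0(z)+O(z^{n+1}),\ z,\ p+O(z^{n+1})\big),
\]
where the errors are smooth in $(p,z)$. By~\eqref{eq:FG}, at this point
\[
  a_p=r(z)\Big(1+\frac{z^n}{2m}\tr_\sigma\Theta(p)+O(z^{n+1})\Big).
\]
Raising this to the power $n$, integrating, and comparing with~\eqref{eq:V0expansion} gives the integral formula. Finally, the function $\alpha:=za_p$ is smooth up to $z=0$, where $\alpha=1$ and $\bar kz=1$. Therefore
\[
  a_p'=z^2\,\bar k(\alpha/z)=z\,\bar k\alpha-\alpha\,\bar kz\longrightarrow-1 .\qedhere
\]
\end{proof}

\section{The reverse isoperimetric inequality}\label{sec:rii}

In this section we use the source of type~(a). By Theorem~\ref{thm:needle}\ref{it:concave} and~\ref{it:infinity},
\begin{equation}\label{eq:slope}
  a_p'\le-1\qquad\text{on }(-\infty,\ell(p)).
\end{equation}

\begin{proposition}\label{prop:formula}
The limit~\eqref{eq:Vdef} exists in $[0,\infty]$, and
\begin{equation}\label{eq:formula}
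  V=\frac1n\int_C a_p(\ell(p))^n\,\de p+\int_C\int_{-\infty}^{\ell(p)}(-a_p'-1)\,a_p^m\,\de\lambda\,\de p .
\end{equation}
\end{proposition}
\begin{proof}
Write $a_p^m=-\frac1n(a_p^n)'-(-a_p'-1)a_p^m$. By Theorem~\ref{thm:needle}\ref{it:disint} and~\ref{it:infinity},
\begin{align*}
  \mm(B_\delta)&=\int_C\int_{\lambda_\delta(p)}^{\ell(p)}a_p^m\,\de\lambda\,\de p\\
  &=V_0(|\Sigma_\delta|)+O(\delta)-\frac1n\int_Ca_p(\ell(p))^n\,\de p-\int_C\int_{\lambda_\delta(p)}^{\ell(p)}(-a_p'-1)\,a_p^m\,\de\lambda\,\de p .
\end{align*}
The last integrand is nonnegative by~\eqref{eq:slope}, so the claim follows by monotone convergence.
\end{proof}

For the case of equality we use the following part of the classification of vacuum spacetimes with a shear-free, twist-free, expanding null congruence. It is due to Robinson and Trautman~\cite{RT} for $D=4$ and to Podolsk\'y and Ortaggio~\cite{PO} for general $D$.

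\begin{proposition}[\cite{RT,PO}]\label{prop:RT}
Let $m\ge2$, and suppose that the metric
\begin{equation}\label{eq:RT}
  g=-f\,\de w^2+2\,\de w\,\de r+r^2\sigma_{AB}(\de x^A+b^A\de w)(\de x^B+b^B\de w)
\end{equation}
on $\RR\times(r_h,\infty)\times S^m$, where $f$ and $b^A$ depend on $(w,r,x)$, satisfies $\Ric=\epsilon ng$. Then $b$ is independent of $r$. If $b=0$, then $f=1-\epsilon r^2-\mu\,r^{1-m}$ with $\mu$ independent of $r$.
\end{proposition}

Briefly, the $rA$-components of the equations give $b=b_0+r^{-n}b_1$ with $b_0,b_1$ independent of $r$. The trace-free angular components then force $b_1=0$, and the angular trace determines $f$.

\begin{proof}[Proof of Theorem~\ref{thm:rii}]
By~\eqref{eq:formula}, \eqref{eq:slope}, H\"older's inequality and Theorem~\ref{thm:needle}\ref{it:horizon},
\begin{equation}\label{eq:chain}
  nV\ge\int_Ca_p(\ell(p))^n\,\de p
  \ge\omega^{-1/m}\Big(\int_Ca_p(\ell(p))^m\,\de p\Big)^{n/m}
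  \ge\omega^{-1/m}A^{n/m}=nV_0(A).
\end{equation}

\medskip
Suppose that $A>0$, that $\Ric=\epsilon ng$, and that equality holds throughout~\eqref{eq:chain}. Set $r_h:=(A/\omega)^{1/m}$. For almost every $p$ we then have $a_p'\equiv-1$, $a_p(\ell(p))=r_h$ and $p\in G$. Since $G$ is closed, $G=C$. By transversality $\ell$ is smooth, so the two identities hold for every $p$. By Theorem~\ref{thm:needle}\ref{it:concave}, the shear vanishes. Moreover, every interior point of $B$ lies on exactly one needle.

The flow of $\xi$ carries the transport rays to a family of null geodesics, one from each point $(w,x)\in\RR\times S^m=\sI$. Parametrize each of them by the affine parameter $r:=a_p$. By Theorem~\ref{thm:needle}\ref{it:disint}, $(w,r,x)\in\RR\times(r_h,\infty)\times S^m$ are coordinates on the interior of $M$. They extend locally to $r=r_h$, which corresponds to $\cH$.

In these coordinates $\partial_r=-\dot\gamma_p$ and $\xi=\partial_w+Y$. Hence $\partial_r$ is null and orthogonal to the spheres, and $g(\partial_r,\partial_w)=1$. Since the shear vanishes and $a_p=r$, the induced metric on the spheres divided by $r^2$ is independent of $r$. It equals $\sigma$ by~\eqref{eq:FG}. Thus $g$ has the form~\eqref{eq:RT}, and $b\to0$ as $r\to\infty$, again by~\eqref{eq:FG}.

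By Proposition~\ref{prop:RT}, $b=0$ and $f=1-\epsilon r^2-\mu r^{1-m}$. Since $\cH$ is null, $f=g^{-1}(\de r,\de r)$ vanishes at $r=r_h$. Therefore $\mu=r_h^{m-1}(1-\epsilon r_h^2)$ is constant, and $g$ is the Schwarzschild--(anti-)de Sitter metric.

Conversely, for that metric $\de\mm=r^m\de r\,\de\sigma$ and the coordinate spheres have area $\omega r^m$, so $V=\omega r_h^n/n=V_0(A)$.
\end{proof}

\section{The volume between two horizons}\label{sec:ds}

In this section we assume~\ref{as:cosmo}. The first two inequalities of Theorem~\ref{thm:ds} follow from Theorem~\ref{thm:rii}, applied to $M$ and to the part of $M$ beyond $\cH_c$. For the third we use a source of type~(b), chosen so that all the needles start with the same logarithmic derivative. We then bound this derivative by following the rays back to $\sI$.

\medskip
For a source of type~(b), write $k:=\dot\gamma_p(0)$ and $\theta:=-\dv_Ck$. Then $a_p(0)=1$ and $a_p'(0)=-\theta(p)/m$, and the total mass of $\de p$ is $A_c$. The use of a principal eigenfunction to select a section of a horizon is standard, cf.~\cite{Mars}.

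\begin{lemma}\label{lem:cmc}
There is a source of type~{\rm(b)} for which $\theta$ is constant.
\end{lemma}
\begin{proof}
On $T\cH_c$, the form $g(\nabla_X\xi,X')$ is symmetric because $\xi$ is normal to $\cH_c$, and antisymmetric because $\xi$ is Killing. So it vanishes. Hence $\nabla_\xi\xi=\kappa\xi$ and $\nabla_X\xi=\eta(X)\xi$ for $X\in TS_c$, for a function $\kappa$ and a one-form $\eta$ on $S_c$.

By the Raychaudhuri equation $\Ric(\xi,\xi)=0$ on $\cH_c$. By~\ref{as:nec}, $\xi$ then minimizes $\Ric(v,v)$ over the null cone, so $\Ric(\xi,X)=0$ for $X\in T\cH_c$. The identity $X\kappa=-\Ric(\xi,X)$, see~\cite[Sect.~12.5]{Wald}, shows that $\kappa$ is constant.

\medskip
Give $S_c$ the metric induced on $\{0\}\times S_c$, and let $k_\varphi$ and $\theta_\varphi$ correspond to the graph of $\varphi\in C^\infty(S_c)$. The tangent vectors of the graph are $X_\varphi=X+(X\varphi)\xi$. If $X$ is a vector field on $S_c$ which is parallel at the point under consideration, then
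\[
  \nabla_{X_\varphi}X_\varphi=\Big(g(\nabla_Xk_0,X)+XX\varphi+2\eta(X)X\varphi+\kappa(X\varphi)^2\Big)\xi .
\]
Take the inner product with $-k_\varphi$ and sum over an orthonormal frame. This gives
\[
  -\theta_\varphi=-\theta_0+\Delta\varphi+2\eta(\nabla\varphi)+\kappa|\nabla\varphi|^2 .
\]
If $\kappa\ne0$, the operator $\Delta+2\eta(\nabla\,\cdot\,)-\kappa\theta_0$ has a positive eigenfunction $h$, see~\cite[Lem.~4.1]{AMS}, and we take $\varphi=\kappa^{-1}\log h$. If $\kappa=0$, the operator $\Delta+2\eta(\nabla\,\cdot\,)$ has a one-dimensional cokernel spanned by a positive function, by the same lemma. Its range therefore contains $\theta_0-\theta$ for a suitable constant $\theta$.
\end{proof}

\begin{lemma}\label{lem:willmore}
For the source of Lemma~\ref{lem:cmc} we have $\theta>0$ and $(\theta/m)^mA_c\ge\omega$.
\end{lemma}
\begin{proof}
Let $K_0\subseteq C$ be the set of points $p$ such that the past extension of $\gamma_p$ meets $\sI$ at a point $q(p)$ of the graph of $u^-$, with no focal points in between. By Lemma~\ref{lem:past}, $\pi\circ q$ maps $K_0$ onto $S_\infty$. The set $K_0$ is compact: $u^-$ is continuous, and the absence of focal points is automatic for rays ending on its graph. Since $\sI$ is spacelike, $q$ is smooth near $K_0$. Choose a Borel set $K\subseteq K_0$ which is mapped bijectively onto $S_\infty$.

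\medskip
Give $\sI$ the metric $\de\tau^2+\sigma$, and let $j(p)$ be the Jacobian of $q$. At $q(p)$ we can write $\bar k=v(\partial_z-e)$, where $v>0$ and $e$ is a unit vector tangent to $\sI$. The image of $\de q$ is orthogonal to $e$, and~\eqref{eq:energy} gives $\langle e,\xi\rangle=1/v$.

For $p\in K$, the function $a_p$ is positive and concave on $(-\infty,0]$, so $0<a_p(\lambda)\le1+\theta|\lambda|/m$. In particular $\theta\ge0$. As $\lambda\to-\infty$ we have $za_p\to j^{1/m}$ and $\frac{\de}{\de\lambda}(1/z)=-\bar kz\to-v$. Therefore
\begin{equation}\label{eq:cone}
  v\,j^{1/m}=\lim_{\lambda\to-\infty}\frac{a_p(\lambda)}{|\lambda|}\le\frac\theta m .
\end{equation}

\medskip
The set $q(K)$ is the graph of $u^-$. It meets every orbit of $\xi$ exactly once. The flux of $\xi$ through it is thus equal to the flux through $\{\tau=0\}$, that is,
\[
  \int_K\frac jv\,\de p=\omega .
\]
Being the graph of a continuous function, $q(K)$ separates the two ends of $\sI$. Its image under the $1$-Lipschitz map $(\tau,x)\mapsto x$ is therefore all of $S^m$, whence $\int_Kj\,\de p\ge\omega$. By H\"older's inequality and~\eqref{eq:cone},
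\[
  \omega\le\int_Kj\,\de p
  \le\Big(\int_Kjv^m\,\de p\Big)^{1/n}\Big(\int_K\frac jv\,\de p\Big)^{m/n}
  \le\big((\theta/m)^mA_c\big)^{1/n}\omega^{m/n}.
\]
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Use the source of Lemma~\ref{lem:cmc} and set $\rho:=m/\theta$. By Lemma~\ref{lem:willmore}, $0<\rho\le(A_c/\omega)^{1/m}$. By concavity, $a_p'\le-1/\rho$ on every needle. In particular $a_p(\ell(p))\le1$, so $A_h\le A_c$ by Theorem~\ref{thm:needle}\ref{it:horizon}. By Theorem~\ref{thm:needle}\ref{it:disint},
\[
  \mm(O)\le\rho\int_C\int_0^{\ell(p)}(-a_p')\,a_p^m\,\de\lambda\,\de p
  =\frac\rho n\Big(A_c-\int_Ca_p(\ell(p))^n\,\de p\Big).
\]
By H\"older's inequality and Theorem~\ref{thm:needle}\ref{it:horizon}, the last integral is at least $A_h^{n/m}A_c^{-1/m}$. Hence
\[
  \mm(O)\le\frac{\rho}{nA_c^{1/m}}\big(A_c^{n/m}-A_h^{n/m}\big)\le V_0(A_c)-V_0(A_h).\qedhere
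\]
\end{proof}

\section{Application: the thermodynamic volume}\label{sec:smarr}

The thermodynamic volume can be computed from the first law or, equivalently by scaling, from the Smarr relation~\cite{KRT,CGKP,DKKMT}. In this section we check that the Smarr relation holds with the volume~\eqref{eq:Vdef}.

\medskip
Assume that $\Theta$ is trace-free, that is, $\tr_\sigma\Theta=-\epsilon\,\Theta_{\tau\tau}$. This is the case in vacuum. The mass, and the angular momentum associated with $Y$, are
\[
  E:=\frac{n}{16\pi}\int_{S^m}\Theta_{\tau\tau}\,\de\sigma,\qquad
  J_Y:=-\frac{n}{16\pi}\int_{S^m}\Theta(\partial_\tau,Y)\,\de\sigma,
\]
see~\cite{HIM}. If $Y=\sum_i\Omega_i\partial_{\phi_i}$, then $J_Y=\sum_i\Omega_iJ_i$. Let $\nu$ be the future unit normal of the slice $\{t=0\}$. For a closed hypersurface $\Sigma$ of this slice, with unit normal $e$ pointing towards infinity, consider the Komar integral
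\[
  \mathcal K(\Sigma):=\int_\Sigma g(\nabla_\nu\xi,e)\,\de A .
\]
If $\xi$ is null on $\cH$ with surface gravity $\kappa$, then $\mathcal K(H)=\kappa A$.

\begin{proposition}[Smarr relation]\label{prop:smarr}
With $P=-\Lambda/8\pi$ and $V$ as in~\eqref{eq:Vdef},
\[
  (D-3)E=(D-2)\Big(\frac{\mathcal K(H)}{8\pi}+J_Y\Big)-2PV+\frac{D-2}{8\pi}\int_{\{t=0\}}(\Ric-\epsilon ng)(\xi,\nu).
\]
\end{proposition}
\begin{proof}
The divergence in the slice of the one-form $g(\nabla_\nu\xi,\cdot)$ is $\Ric(\xi,\nu)$, and $-g(\xi,\nu)$ is the lapse. Hence
\begin{equation}\label{eq:komar}
  \mathcal K(\Sigma_\delta)-\mathcal K(H)=-\epsilon n\,\mm(B_\delta)+\int_{\{0\}\times B_\delta}(\Ric-\epsilon ng)(\xi,\nu).
\end{equation}

Write the metric induced by $g$ on the level sets of $z$ as $\epsilon N^2\de\tau^2+h(\de x+\beta\,\de\tau,\de x+\beta\,\de\tau)$, and let a dot denote $z\partial_z$. By~\eqref{eq:FG},
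\[
  N=\frac1z-\frac{\epsilon z}{4}+\frac\epsilon2z^m\Theta_{\tau\tau}+O(z^n),\qquad
  \sigma(\beta,\cdot)=z^n\Theta(\partial_\tau,\cdot)+O(z^{n+1}).
\]
The pair $\big(z\partial_z,(\partial_\tau-\beta)/N\big)$ has the same exterior product as $(\nu,e)$. Since $\nabla\xi$ is antisymmetric, we may use it to compute the Komar integrand. The field $z\partial_z$ is a gradient and commutes with $\xi$, so
\begin{align*}
  g(\nabla_\nu\xi,e)&=\tfrac12(\mathcal L_{z\partial_z}g)\Big(\xi,\frac{\partial_\tau-\beta}{N}\Big)
  =\epsilon\dot N+\frac{h(\dot\beta,\beta+Y)}{2N}\\
  &=-\epsilon\,r(z)+\frac{z^m}{2}\Big(m\,\Theta_{\tau\tau}+n\,\Theta(\partial_\tau,Y)\Big)+O(z^n).
\end{align*}
Integrate over $\Sigma_\delta$, using $\tr_\sigma\Theta=-\epsilon\Theta_{\tau\tau}$ and then~\eqref{eq:V0expansion}:
\begin{align*}
  \mathcal K(\Sigma_\delta)&=-\epsilon\,\omega\,r(\delta)^n+8\pi(E-J_Y)+O(\delta)\\
  &=-\epsilon nV_0(|\Sigma_\delta|)+8\pi\Big(\frac{m-1}{m}E-J_Y\Big)+O(\delta).
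\end{align*}
Substitute this in~\eqref{eq:komar}, multiply by $m/8\pi$, and let $\delta\to0$. Since $2P=-\epsilon nm/8\pi$, the claim follows.
\end{proof}

In vacuum the last term in Proposition~\ref{prop:smarr} vanishes, and what remains is the Smarr relation of~\cite{KRT,CGKP,DKKMT}. For an electrically charged Einstein--Maxwell black hole the last term is the usual contribution $(D-3)\Phi Q$ of the charge. In both cases $V$ is the thermodynamic volume, so Theorems~\ref{thm:rii} and~\ref{thm:ds} are the conjectured inequalities. Combining Theorem~\ref{thm:rii} with Proposition~\ref{prop:smarr} gives the following statement, which involves only quantities measured on the horizon and at infinity.

\begin{corollary}\label{cor:mass}
Let $(M,g)$ be a vacuum stationary exterior with $\Lambda<0$ and $D\ge4$. Suppose that its horizon is a nonempty Killing horizon of $\xi=\partial_\tau+\sum_i\Omega_i\partial_{\phi_i}$, with surface gravity $\kappa$ and area $A$. Then
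\[
  (D-3)E\le(D-2)\Big(\frac{\kappa A}{8\pi}+\sum_i\Omega_iJ_i\Big)-\frac{|\Lambda|}{4\pi}V_0(A),
\]
with equality if and only if $g$ is a Schwarzschild--anti-de Sitter metric.
\end{corollary}

\end{document}
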